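\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\renewcommand{\thethm}{\Alph{thm}}

\newcommand{\F}{{\mathcal F}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\W}{{\mathcal W}}
\newcommand{\Y}{{\mathcal Y}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\tY}{\widetilde{\mathcal Y}}
\newcommand{\tW}{\widetilde{\mathcal W}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
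\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Finiteness properties and Galois conjugation]
{Finiteness properties of projective groups under Galois conjugation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n\ge 2$ we construct a smooth complex projective $n$-fold whose
fundamental group is of type $\F_n$ but not $FP_{n+1}$, whose universal cover is
Stein and $(n-1)$-connected, and which has a Galois conjugate with
word-hyperbolic fundamental group. Thus the failure of finiteness discovered by
Dimca, Papadima and Suciu can be undone by an automorphism of $\C$, in every
degree. Any finite list of finiteness lengths allowed by finite presentability
occurs in a single Galois orbit. We also give two conjugate surfaces for which
Koll\'ar's question on quasi-projective classifying spaces has opposite answers.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

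\subsection{}
A group $G$ is of type $\F_n$ if some $K(G,1)$ has finite $n$-skeleton. It is of
type $FP_n(\Bbbk)$, for a commutative ring $\Bbbk$, if the trivial module $\Bbbk$
has a projective $\Bbbk G$-resolution that is finitely generated through degree
$n$. We write $FP_n$ when $\Bbbk=\Z$. The \emph{finiteness length} of $G$ is the
supremum of the $n$ for which $G$ is of type $\F_n$. It is at least $2$ for a
\emph{projective group}, that is, the fundamental group of a smooth connected
complex projective variety.

Koll\'ar \cite[\S0.3.1]{Ko} asked whether every projective group is commensurable,
up to finite kernels, to a group with a quasi-projective classifying space. Dimca,
Papadima and Suciu \cite[Theorem~A]{DPS} showed that this fails. For each $n\ge2$
they found a smooth projective $n$-fold with Stein, $(n-1)$-connected universal
cover, whose fundamental group is of type $\F_n$ and not $FP_{n+1}$. Further
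examples are due to Llosa Isenrich \cite{Ll}, Bridson and Llosa Isenrich
\cite{BL}, Nicol\'as and Py \cite{NP}, and Llosa Isenrich and Py \cite{LP}. These
arise as fibers of maps to curves or tori, or as fiber products over curves.

\subsection{}
Applying $\sigma\in\Aut(\C)$ to the equations of a variety $M$ gives its
\emph{Galois conjugate} $M^\sigma$. The two are isomorphic as abstract schemes, so
their fundamental groups have the same profinite completion. The groups themselves
may differ, as shown by Serre \cite{Se} and, for locally symmetric varieties, by
Milne and Suh \cite{MS}. In those examples both groups are of type $\F_\infty$.

One may therefore ask whether the finiteness length of $\pi_1(M)$ is an algebraic
invariant of $M$. For the varieties of \cite{DPS} it is, since their construction
commutes with $\sigma$. Some of their groups are even determined, among residually
finite K\"ahler groups, by their profinite completions \cite{HLPSV}. For abstract
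groups, on the other hand, Lubotzky \cite{Lu} showed that the profinite completion
does not determine the finiteness length.

\subsection{}
Our main result retains every conclusion of \cite[Theorem~A]{DPS}, and shows that
the finiteness length can nevertheless become infinite after conjugation.

\begin{thm}\label{thm:main}
Let $n\ge2$, and let $K\subset\RR$ be a real quadratic field. There is a smooth
connected projective variety $M$ of dimension $n$, with fundamental group $G$,
such that:
\begin{enumerate}
\item\label{a1} The universal cover $\tM$ is Stein, and is homotopy equivalent to
an infinite wedge of $n$-spheres.
\item\label{a2} $G$ is of type $\F_n$, and is not of type $FP_{n+1}(\Bbbk)$ for any
commutative ring $\Bbbk\neq0$.
\item\label{a3} $G$ is not commensurable, up to finite kernels, to any group of
type $FP_{n+1}$.
\item\label{a4} For every $\sigma\in\Aut(\C)$ that is non-trivial on $K$, the group
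$\pi_1(M^\sigma)$ is word-hyperbolic, hence of type $\F_\infty$. It is the
fundamental group of a smooth projective orbifold whose universal cover is a
contractible manifold. The universal cover of $M^\sigma$ is again Stein and
$(n-1)$-connected.
\end{enumerate}
\end{thm}

So none of the properties $\F_m$ and $FP_m(\Bbbk)$ with $3\le m\le\infty$ is
invariant under conjugation. In fact the finiteness lengths of conjugate varieties
can be prescribed independently.

\begin{cor}\label{cor:list}
Given $n_1,\dots,n_s\in\{2,3,\dots,\infty\}$, there are mutually conjugate smooth
projective varieties $M_1,\dots,M_s$, with Stein universal covers, such that
$\pi_1(M_i)$ has finiteness length $n_i$.
\end{cor}

The hyperbolic groups in Theorem \ref{thm:main} contain torsion, and we do not
prove that they are virtually torsion-free. Their classifying objects are
therefore orbifolds rather than varieties. For $n=2$, a second construction gives
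a variety.

\begin{thm}\label{thm:asph}
There are a smooth connected projective surface $M$ and $\sigma\in\Aut(\C)$ such
that $M^\sigma$ is aspherical, while $\pi_1(M)$ is not commensurable, up to finite
kernels, to any group of type $FP_3$.
\end{thm}

Koll\'ar's question thus has a negative answer for $M$ and a positive one for
$M^\sigma$. We leave open whether $M^\sigma$ can be made aspherical in Theorem
\ref{thm:main}.

\subsection{}
We start from a finite hyperplane arrangement $\A_0$ carrying an orbifold with the
required finiteness length (Section \ref{sec:model}). This is a variant of the
quasi-projective examples of \cite{DPS2}, and is analyzed by Bestvina--Brady Morse
theory \cite{BB}. We place $\A_0$ in a compact arithmetic ball quotient of high
level. On the ball, the resulting infinite arrangement looks like a part of $\A_0$
at every point, up to a large scale. After conjugation, only configurations with a
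common point remain (Section \ref{sec:galois}). A local-to-global theorem (Section
\ref{sec:sparse}) computes the topology on both sides. Theorem \ref{thm:main} is
deduced in Section \ref{sec:proof}, and Theorem \ref{thm:asph} in Section
\ref{sec:surface}.

Several ingredients have earlier sources. Controlling intersections of totally
geodesic hypersurfaces by congruences goes back to Millson \cite{Mi}. Gram
matrices that are realized at only one archimedean place are familiar from Kudla's
work \cite{Ku}. The branched covers we need exist by a theorem of Stover and Toledo
\cite{ST}. Orbifolds along totally geodesic divisors were used by Eyssidieux and
by Hu and Wu to study finite quotients of projective groups; see \cite{HW}. For
orthogonal arrangements, asphericity of branched covers follows from curvature
arguments, as in Allcock \cite{Al}. Our arrangements are not orthogonal.

\section{Sparse arrangements in the complex ball}\label{sec:sparse}

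In this section we reduce the topology of a branched cover of the ball to that of
its local models.

\subsection{}
Let $\BB\subset\C^n$ be a round ball with center $o$. We view it as the set of
negative lines of a Hermitian form of signature $(n,1)$, with the invariant metric
$d$ of curvature between $-4$ and $-1$. If $x,y$ are vectors of norm $-1$, and $x_W$
is the projection of $x$ to a positive definite subspace $W$, then
\[
\cosh d(x,y)=|\langle x,y\rangle|,\qquad
\sinh^2 d(x,W^\perp)=\langle x_W,x_W\rangle .
\]
Fix $\delta$ such that geodesic triangles are $\delta$-slim. The word \emph{convex}
refers to the affine structure of $\C^n$. Open metric balls $B(x,r)$ and metric
neighborhoods of complex hyperplanes are ellipsoids, hence convex.

A \emph{flat} of a set of complex hyperplanes is a non-empty intersection of some
of them in $\BB$; we count $\BB$ as a flat. The set is \emph{central} if its members
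have a common point in $\BB$. Two sets are \emph{congruent} if they differ by an
automorphism of $\BB$.

Let $\cC$ be a finite collection of finite sets of hyperplanes, closed under taking
subsets. Assume that the normal vectors of each member of $\cC$ span a
non-degenerate subspace. A \emph{$\cC$-set} is a set congruent to a member of
$\cC$. For a $\cC$-set $S$, put $m_S(x)=\max_{H\in S}d(x,H)$.

\begin{lemma}\label{lem:c}
There is a constant $c>0$ such that, for every $\cC$-set $S$:
\begin{enumerate}
\item If $S$ is central, then $d(x,\bigcap S)\le m_S(x)+c$ for all $x$.
\item If $S$ is not central, there is a point $x_S$ such that every flat of $S$
meets $B(x_S,c)$, and $d(x,x_S)\le m_S(x)+c$ for all $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
It suffices to treat one $S$. Let $W$ be the span of its normals, and write
$x=x'+x''$ with $x'\in W$ and $x''\in W^\perp$. Fix an auxiliary norm. Since $W$ is
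non-degenerate, $\|x'\|\le C\sinh m_S(x)$. If $S$ is central, then $W$ is positive
definite and (1) follows. Otherwise $W^\perp$ is positive definite, and
$\langle x'',x''\rangle=-1-\langle x',x'\rangle$ gives $\|x\|\le C'\sinh m_S(x)$.
Then (2) holds for any fixed $x_S$, once $c$ is large.
\end{proof}

\subsection{}\label{ss:defs}
An infinite arrangement $\A$ is \emph{$(\cC,R)$-sparse} if the hyperplanes of $\A$
meeting any given ball of radius $R$ form a $\cC$-set. We assume $R>3c$. Write
$S(V)$ for the set of hyperplanes of $\A$ meeting $V$. A \emph{piece} is a convex
open set $V\subset\BB$ such that $S(V)$ is a $\cC$-set and $V$ meets every flat of
$S(V)$. It is \emph{central} if $S(V)$ is.

A \emph{cluster} is a maximal $\cC$-set $S\subset\A$ that is not central. Its
\emph{core} is the convex set $O_S=\{m_S<2c\}$. We have
$B(x_S,c)\subset O_S\subset B(x_S,3c)$, so $O_S$ is a piece with $S(O_S)=S$.

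A \emph{branched orbifold} $\Y$ over an arrangement consists of a complex manifold
$Y$, a finite branched covering from $Y$ to the ambient domain that is unramified
off the hyperplanes, and a simple normal crossing divisor in $Y$ lying over the
hyperplanes. Each component of this divisor is given orbifold order $2$. We write
$\Y_U$ for the part over an open set $U$. Homotopy groups of orbifolds are those of
their classifying spaces. An orbifold is \emph{developable} if its isotropy groups
inject into the fundamental groups of its components; equivalently, its components
are covered by manifolds.

The flow of a vector field tangent to all the hyperplanes lifts to the covering
over their complement. It extends by continuity to $Y$ and to the orbifold charts,
and it carries isotropy groups to isotropy groups. Suppose that the forward flow
preserves open sets $U\subset U'$ and takes each point of $U'$ into $U$. Then it
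takes each compact subset of $U'$ into $U$. Hence $\Y_U\to\Y_{U'}$ is a weak homotopy
equivalence, and one side is developable if the other is. In this situation we say
that $U'$ \emph{flows into} $U$.

\begin{lemma}\label{lem:convex}
\begin{enumerate}
\item Consider a finite affine arrangement and convex open sets
$U\subset U'\subset\C^n$. If every flat meeting $U'$ meets $U$, then $U'$ flows into
$U$.
\item If $V$ is a central piece, then each component of $\Y_V$ has contractible
universal cover, and its fundamental group is one of its isotropy groups.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Choose $q_F\in F\cap U$ for each flat $F$ meeting $U'$, and let $Q\subset U$ be
the convex hull of these points. Near a point whose smallest flat is $F$, the field
$z\mapsto q_F-z$ is tangent to the hyperplanes. A partition of unity gives a
tangent field $q(z)-z$ on $U'$ with $q(z)\in Q$. Its orbits satisfy
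$z(t)\in e^{-t}z(0)+(1-e^{-t})Q$, which proves the claim.

(2) By (1), we may replace $V$ by a small round ball about a point of
$V\cap\bigcap S(V)$. Each component of $\Y_V$ is then the quotient of a chart by an
isotropy group. The radial contraction of the ball lifts to a contraction of the
chart.
\end{proof}

\begin{theorem}\label{thm:sparse}
There is $R_0$, depending only on $\cC$, with the following property. Let $\A$ be
$(\cC,R)$-sparse with $R\ge R_0$. Let $\Y$ be a connected branched orbifold over
$(\BB,\A)$ that is developable over every core.
\begin{enumerate}
\item The universal cover $\tY$ is a manifold. The components $C$ of the preimages
of the cores in $\tY$ are simply connected, and
\[
\bigoplus\nolimits_C H_q(C,\Z)\xrightarrow{\ \cong\ }H_q(\tY,\Z)\qquad(q\ge1).
\]
\item If all members of $\cC$ are central, then $\tY$ is contractible, and it is
Gromov hyperbolic for the length metric pulled back from $\BB$.
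\end{enumerate}
\end{theorem}

\subsection{}\label{ss:part1}
We prove Part (1) by exhausting $\BB$ with balls about $o$, and crossing nearby
critical points of the distance function in groups. Put $|x|=d(o,x)$ and
$B_t=B(o,t)$.

\emph{Step 1: grouping.} For each flat $F$, let $p_F$ be its point nearest to $o$.
Let $\cP$ consist of the points $p_F$ and one point $x_S$ for each cluster $S$. Let
$k$ be the largest size of a member of $\cC$, and put $\nu=3\cdot2^k$ and
$\rho_0=10(c+\delta)$. Assume $R>2\cdot100^{\nu+1}\rho_0$.

At most $\nu$ flats and points of $\cP$ lie within $R/2$ of a given $p\in\cP$. So
there is a scale $\rho(p)=100^j\rho_0$, with $0\le j\le\nu$, such that
\begin{equation}\label{eq:gap}
\text{no flat and no point of $\cP$ has distance from $p$ in }
[\rho(p),100\rho(p)).
\end{equation}
Run through $\cP$ in order of decreasing scale. Retain $p$ unless it lies in
$B(x,\rho(x))$ for a point $x$ retained earlier. The balls $B(x,\rho(x))$ about the
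retained points cover $\cP$. By \eqref{eq:gap}, the balls $B(x,10\rho(x))$ have
disjoint closures.

List the retained points as $x_0,x_1,\dots$ so that $t_i=|x_i|-5\rho(x_i)$ is
non-decreasing; then $t_i\to\infty$. Since $o=p_\BB$ belongs to $\cP$, we have
$|x_0|<\rho(x_0)$, and $|x_i|\ge100\rho(x_i)$ for $i\ge1$. Put
\[
V_i=B(x_i,10\rho(x_i)),\qquad V_i^-=V_i\cap B_{t_i}.
\]

\emph{Step 2: the pieces.} Write $x=x_i$ and $\rho=\rho(x_i)$. By \eqref{eq:gap},
all hyperplanes of $S(V_i)$ meet $B(x,\rho)$. By Lemma \ref{lem:c}(1) and
\eqref{eq:gap}, so do all flats of $S(V_i)$. Hence $V_i$ is a piece.

For a cluster $S$, the point $x_S$ lies in exactly one $B(x_i,\rho(x_i))$. Then
$O_S\subset V_i$, so $S=S(V_i)$ by maximality, and $V_i$ flows into $O_S$.
Conversely, suppose that $S(V_i)$ is not central, and let $S$ be a cluster
containing it. Lemma \ref{lem:c}(2), applied to $S(V_i)$, gives
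$d(x_S,x)\le\rho+3c$. Hence $x_S\in B(x,\rho)$ by \eqref{eq:gap}. So the clusters
correspond bijectively to the non-central $V_i$.

Call a flat $F$ of $S(V_i)$ \emph{new} if $p_F\in B(x,\rho)$, and \emph{old}
otherwise. New flats miss $B_{t_i}$. For $i=0$ all flats are new, because
$|p_F|<2\rho$. Let $i\ge1$, and let $x(s)$ be the point of the geodesic $[x,o]$ at
distance $s$ from $x$. We claim that every old flat satisfies
\begin{equation}\label{eq:old}
d(x(s),F)\le2\delta\qquad(2\rho\le s\le9\rho).
\end{equation}
Choose $y\in F\cap B(x,\rho)$. The point $x(s)$ is within $2\delta$ of
$[x,y]\cup[y,p_F]\cup[p_F,o]$. Its distance from $[x,y]$ is at least $\rho$. The
nearest-point projection to $F$ is $1$-Lipschitz and sends $[p_F,o]$ to $p_F$, and
$d(p_F,y)\ge99\rho$. So $x(s)$ is at least $89\rho$ away from $[p_F,o]$. This leaves
$[y,p_F]\subset F$, and proves \eqref{eq:old}.

By \eqref{eq:old} at $s=2\rho$ and $s=9\rho$, and Lemma \ref{lem:c}(2), the old
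hyperplanes form a central set. Their intersection, and every old flat, comes
within $2\delta+c$ of $x(7\rho)$. Since $B(x(7\rho),2\rho)\subset V_i^-$, the set
$V_i^-$ is a central piece that meets every old flat.

\emph{Step 3: the exhaustion.} Put
\[
\Omega_i=B_{t_i}\cup V_0\cup\dots\cup V_{i-1},\qquad \Omega_i'=\Omega_i\cup V_i .
\]
Then $\Omega_0'=V_0$ and $\Omega_i\cap V_i=V_i^-$. We show that $\Omega_{i+1}$ flows
into $\Omega_i'$. Let $y$ lie in the compact set
$\overline{\Omega}_{i+1}\setminus\Omega_i'$, and let $F$ be the smallest flat
through $y$. We choose $q\in F$ with $|q|<|y|$.

Suppose $y\in\partial V_j$ with $j\le i$. Then $F$ is a flat of $S(V_j)$, by
\eqref{eq:gap}. Take $q=p_F$ if $F$ is new, and $q\in F\cap V_j^-$ if $F$ is old. In
the second case $|q|<t_j\le t_i\le|y|$. In both cases $q\in V_j$.

Otherwise $|y|\le t_{i+1}$, and we take $q=p_F$. Here $y\ne p_F$, since points of
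$\cP$ outside $V_0\cup\dots\cup V_i$ are farther than $t_{i+1}$ from $o$.

On a small neighborhood of $y$, the field $q-z$ is tangent to the hyperplanes,
strictly decreases $|z|$, and points inward along each $\partial V_j$ with $j\le i$.
Add finitely many such fields, multiplied by bump functions whose sum is positive
on $\overline{\Omega}_{i+1}\setminus\Omega_i'$. The forward flow preserves every
$B_t$ and every $V_j$ with $j\le i$. No forward orbit stays in
$\overline{\Omega}_{i+1}\setminus\Omega_i'$, because $|z|$ decreases at a uniform
rate there. This proves the claim.

\emph{Step 4: gluing.} Each $\Y_{V_i}$ is developable, by Step 2, Lemma
\ref{lem:convex}(2) and the hypothesis. Assume that $\Y_{\Omega_i}$ is developable.
The fundamental groups of the components of $\Y_{V_i^-}$ are isotropy groups, so
they inject on both sides of the union
$\Y_{\Omega_i'}=\Y_{\Omega_i}\cup\Y_{V_i}$. Van Kampen's theorem describes each
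component of this union by a graph of groups, and vertex groups of a graph of
groups inject. Hence $\Y_{\Omega_i'}$ is developable, and by Step 3 so is
$\Y_{\Omega_{i+1}}$.

In the limit, $\Y$ is developable, and all components over $\Omega_i$, $V_i$ and
$V_i^-$ are $\pi_1$-injective in $\Y$. Their lifts to $\tY$ are thus simply
connected, and those over central pieces are contractible. By Mayer--Vietoris and
Step 3, $H_q(\tY)$ is, for $q\ge2$, the direct sum of the groups $H_q$ of the
preimages of the $V_i$. For $q=1$ all these groups vanish. Only the non-central
$V_i$ contribute, and they flow into the cores. \hfill\qed

\subsection{}
We turn to Part (2). There are no clusters, so $\tY$ is contractible by Part (1).
For hyperbolicity we use Gromov's local-to-global theorem
\cite[Theorem~A.1]{Cou}: a simply connected length space is hyperbolic if all its
balls of some radius greater than $10^7\delta_0$ are $\delta_0$-hyperbolic.

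Let $\tilde x\in\tY$ lie over $x$. Choose $r\in(R/2,R)$ such that no hyperplane has
distance from $x$ in $[r-c,r]$. By Lemma \ref{lem:c}(1), the hyperplanes meeting
$\overline B(x,r)$ have a common point $q\in B(x,r)$. Let $C$ be the component over
$\overline B(x,r)$ that contains $\tilde x$, with its own length metric. It is
compact, by Lemma \ref{lem:convex}(2), and it contains the ball of radius $R/8$
about $\tilde x$ isometrically. It suffices to show that $C$ is
$\delta_0$-hyperbolic for an absolute constant $\delta_0$.

Call $d(q,\cdot)$ the height. Geodesic contraction toward $q$ preserves the
hyperplanes, so it lifts to a contraction of $C$ to a point. Since the curvature is
at most $-1$, radial projection to height $a$ multiplies the length of a path lying
above height $a+s$ by at most $e^{-s}$. For $a\le0$, we read this projection as the
constant map.

Take a loop of length greater than $40$, with highest point at height $b$. Follow
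it for length $20$ in both directions from that point. If one of these arcs stays
above height $b-3$, replace it by two radial segments and its projection to height
$b-4$. The new arc has length at most $8+20/e<16$. Otherwise, some subarc of length
at most $40$ through the highest point has its ends at height $b-3$ and lies above
that height. A length of at least $4$ lies above height $b-2$, so projection to
height $b-3$ shortens this arc by more than $2$.

Thus a loop of length $\ell$ is filled by at most $\ell/2+1$ loops of length at most
$80$. This linear isoperimetric inequality has absolute constants, and gives
$\delta_0$ by \cite[III.H.2.9]{BH}. \hfill\qed

\section{Galois conjugates of arithmetic arrangements}\label{sec:galois}

We now produce sparse arrangements and determine their conjugates.

\subsection{}\label{ss:arith}
Let $K\subset\RR$ be real quadratic, and put $E=K(\sqrt{-1})$. Let $\iota$ be the
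inclusion of $E$ in $\C$, and let $\iota'$ be the other embedding fixing
$\sqrt{-1}$. Let $h$ be an $\cO_E$-valued Hermitian form on $L=\cO_E^{n+1}$, of
signature $(n,1)$ at $\iota$ and positive definite at $\iota'$. Let $\BB$ be its ball
at $\iota$. For $N\ge3$, the principal congruence subgroup $\Gamma(N)$ of $U(L,h)$
is torsion-free, and acts freely and cocompactly on $\BB$.

Fix a finite set $\A_0$ of hyperplanes $v_j^\perp$ of $\BB$, with $v_j\in L$, and put
$d_j=h(v_j,v_j)$. A \emph{hyperplane of type $j$} is one of the form $v^\perp$, where
\[
v\in v_j+NL,\qquad h(v,v)=d_j .
\]
These form a locally finite, $\Gamma(N)$-invariant family. For a subgroup
$\Gamma\subset\Gamma(N)$ of finite index, they define a divisor $D_j$ on the
projective manifold $X=\Gamma\backslash\BB$.

\begin{prop}\label{prop:gram}
Given $R$, the following holds for all large $N$, all $\Gamma$, and all
$\sigma\in\Aut(\C)$. The universal cover of $X^\sigma$ is a ball, in which the
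preimage of $D_j^\sigma$ is a union of hyperplanes, again said to be of type $j$.
The hyperplanes meeting a ball of radius $R$ have distinct types. Any set of them
has normals that span a non-degenerate subspace and, suitably scaled, have Gram
matrix $(\sigma h(v_j,v_l))$, where $j,l$ run over the types in the set.
\end{prop}

\begin{proof}
We use repeatedly that an element of $N\cO_E$ which is bounded at both complex
places, independently of $N$, vanishes for large $N$.

First let $\sigma=\mathrm{id}$. Suppose that $v^\perp$ and $v'^\perp$, of types $j$
and $l$, meet a ball of radius $R$. Then $|h(v,v')|^2\le d_jd_l\cosh^2 2R$ at
$\iota$, and the Cauchy--Schwarz inequality gives a bound at $\iota'$. Hence
\begin{equation}\label{eq:inner}
h(v,v')=h(v_j,v_l).
\end{equation}
The form $h$ is anisotropic over $E$, so all $E$-subspaces are non-degenerate. If
$j=l$, then $h(v-v',v-v')=0$, so $v=v'$. This settles the case
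$\sigma=\mathrm{id}$, and shows that each $D_j$ is smooth.

For general $\sigma$ we use Shimura's family of abelian varieties \cite{Sh}. Put
$V=L\otimes\Q$, so that $V\otimes_\Q\RR=V_\iota\oplus V_{\iota'}$. A point $z\in\BB$
defines a complex structure on this space, equal to $-\sqrt{-1}$ on the line $z$,
and to $\sqrt{-1}$ on $z^\perp$ and on $V_{\iota'}$. Dividing by $L$ gives an abelian
scheme $A\to X$ with an action of $\cO_E$, polarized by
$\tr_{E/\Q}(-\sqrt{-1}\,h)$, and with a trivialization $A[N]\cong L/NL$.

The first de Rham homology of $A/X$ splits into eigenbundles indexed by the
embeddings of $E$. At $\iota$, the Hodge subbundle is the tautological line, and its
Kodaira--Spencer map is an isomorphism. At $\iota'$, the Hodge subbundle is zero.
These statements are algebraic, so they hold for $A^\sigma\to X^\sigma$ at
$\sigma\iota$ and $\sigma\iota'$ respectively.

Let $L'$ be the first integral homology of a fiber of $A^\sigma$. The polarization
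gives a monodromy-invariant Hermitian form $h'$ on $V'=L'\otimes\Q$. By the Riemann
relations, $h'$ is definite at $\sigma\iota'$, hence anisotropic. After a change of
sign if necessary, it has signature $(n,1)$ at $\sigma\iota$, and the Hodge line is
negative. The period map from the universal cover of $X^\sigma$ to the ball $\BB'$ of
$V'_{\sigma\iota}$ is equivariant and locally biholomorphic. Since $X^\sigma$ is
compact, the pulled-back metric is complete. So the period map is a covering, hence
an isomorphism.

For $v^\perp$ of type $j$, the map $\eps_v=h(\cdot,v)v$ defines an endomorphism of
$A$ over the corresponding component of $D_j$. It is $\cO_E$-linear, self-adjoint,
of rank one over $E$, and satisfies $\eps_v^2=d_j\eps_v$. It kills the Hodge line,
and acts on $L/NL$ as $\eps_{v_j}$. Conjugation preserves these properties. So each
component $H$ of the preimage of $D_j^\sigma$ in $\BB'$ determines an endomorphism
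$\eps_H$ of $L'$, equal to $d_j$ times the orthogonal projection onto an $E$-line.
The closed hypersurface $H$ lies in the hyperplane orthogonal to this line, and
therefore equals it. Under the fixed isomorphism $L'/NL'\cong L/NL$, the map
$\eps_H$ reduces to $\eps_{v_j}$.

Let $H_1,\dots,H_m$, of types $j_1,\dots,j_m$, meet a ball of radius $R$, with
$m\le|\A_0|+1$. The two sides of
\begin{equation}\label{eq:trace}
\tr(\eps_{H_1}\cdots\eps_{H_m})=\tr(\eps_{v_{j_1}}\cdots\eps_{v_{j_m}})
\end{equation}
lie in $\cO_E$ and are congruent modulo $N$. At each place, the left side is
$d_{j_1}\cdots d_{j_m}$ times a cyclic product of inner products of unit normals.
These inner products are bounded by $1$ at $\sigma\iota'$ and by $\cosh2R$ at
$\sigma\iota$. So \eqref{eq:trace} holds for large $N$.

For two hyperplanes of the same type, \eqref{eq:trace} gives equality in the
Cauchy--Schwarz inequality at $\sigma\iota'$, so they coincide. Now scale the normal
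of type $j$ to have norm $\sigma(d_j)$. By \eqref{eq:trace}, the Gram matrix has the
same cyclic products of entries as $(\sigma h(v_j,v_l))$. In particular,
corresponding entries have the same modulus. Adjust the phases of the normals so
that the entries agree along a spanning forest of the graph of non-zero entries.
The cyclic products then force all entries to agree. The spans are non-degenerate
because $h'$ is anisotropic.
\end{proof}

\begin{corollary}\label{cor:sparse}
Let $\cC$ be the collection of subsets of $\A_0$. There is a finite collection $\cC'$
of central sets, depending only on $h$ and the $v_j$, such that for every $R$ and
all large $N$:
\begin{enumerate}
\item The arrangement on $\BB$ is $(\cC,R)$-sparse, and the congruences can be
chosen to preserve types.
\item If $\sigma$ is non-trivial on $K$, the arrangement on the universal cover of
$X^\sigma$ is $(\cC',R)$-sparse.
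\end{enumerate}
\end{corollary}

\begin{proof}
By Witt's theorem, a tuple of vectors with non-degenerate span is determined up to
isometry by its Gram matrix. This gives (1), and shows that only finitely many
configurations can occur in (2). If $\sigma$ is non-trivial on $K$, then
$(\sigma h(v_j,v_l))$ is positive semi-definite. The span of the normals is then
positive definite, so the hyperplanes have a common point.
\end{proof}

\section{Double covers and products of trees}\label{sec:model}

This section describes the local model used for Theorem \ref{thm:main}.

\subsection{}\label{ss:model}
Let $n\ge2$. Let $\A_0$ consist of the following hyperplanes of $\C^n$:
\begin{gather*}
H_i^\pm=\{z_i=\pm1\}\quad(1\le i\le n),\\
J_0=\{z_1=0\},\qquad J_i=\{z_i=z_{i+1}\}\quad(0<i<n),\qquad J_n=\{z_n=\tfrac12\}.
\end{gather*}
The $J_i$ have no common point. Every non-empty intersection of members of $\A_0$
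contains a point with all $|z_i|\le1$.

For $S\subset\A_0$, let $f_i(z)$ be the product of the factors $1\mp z$ for which
$H_i^\pm\in S$, and let $C_i$ be the affine curve $y^2=f_i(z)$. Call $S$
\emph{admissible} if $f_i=f_{i+1}$ whenever $0<i<n$ and $J_i\in S$. For admissible
$S$, let $\W_S$ be the orbifold obtained from $C_1\times\dots\times C_n$ by giving
order $2$ to the divisors
\[
\{z_1=0\},\qquad \{(z_i,y_i)=(z_{i+1},y_{i+1})\},\qquad \{z_n=\tfrac12\}
\]
that lie over members of $S$. Over a hyperplane $J_i$ with $0<i<n$, we thus use only
one half of the preimage.

\begin{prop}\label{prop:model}
For admissible $S$, these divisors have simple normal crossings, and the universal
cover of each component of $\W_S$ is an $(n-1)$-connected manifold. The orbifold
$\W=\W_{\A_0}$ is connected, and $H_n(\tW,\Z)\otimes\Bbbk$ is not finitely generated
over $\Bbbk\pi_1(\W)$ for any commutative ring $\Bbbk\ne0$.
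\end{prop}

\begin{proof}
Each component of $C_i$ has universal cover $\C$, with $(z,y)$ equal to
\[
(w,\pm1),\qquad(\pm(1-w^2),w),\qquad\text{or}\qquad(\cos w,\sin w),
\]
according as $f_i$ has degree $0$, $1$ or $2$. On the universal cover $\C^n$ of a
component of $\prod C_i$, put
\[
u_0=w_1,\qquad u_i=w_{i+1}-w_i\quad(0<i<n),\qquad u_n=-w_n .
\]
This identifies $\C^n$ with the hyperplane $\sum u_i=0$ of $\C^{n+1}$. The divisor
over $J_i$ becomes $\{u_i\in\Lambda_i\}$, where $\Lambda_i\subset\RR$ is finite,
possibly empty, or is a finite union of cosets of $2\pi\Z$. The $n+1$ divisors have
no common point, and any $n$ of the $u_i$ are coordinates. So the crossings are
normal.

Let $u_i\colon\Sigma_i\to\C$ be the universal cover of the orbifold $\C$ with points
of order $2$ at $\Lambda_i$. The Riemann surface $\Sigma_i$ is contractible. The
vertical retraction of $\C$ onto $\RR$ lifts to a deformation retraction of
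$\Sigma_i$ onto the graph $T_i=u_i^{-1}(\RR)$, which is therefore a tree. At a point
over $\Lambda_i$, two edges of $T_i$ go up and two go down. The manifold
\[
\tW_S=\Big\{\sum u_i=0\Big\}\subset\Sigma_0\times\dots\times\Sigma_n
\]
is an orbifold cover of our component of $\W_S$. It deformation retracts onto the
zero level of the height function $\eta=\sum u_i$ on $T=T_0\times\dots\times T_n$.

Put the vertices of $T_i$ over $(\Lambda_i\cup\{0\})+2\pi\Z$. Then $\eta$ is a Morse
function in the sense of \cite[\S2]{BB}. Call a vertex of $T$ \emph{critical} if its
$i$-th coordinate lies over $\Lambda_i$ for every $i$. The ascending and descending
links are $n$-spheres at critical vertices, and are contractible at the others. By
the Morse lemma of \cite[\S2]{BB}, $\eta^{-1}[-t,t]$ is obtained from $\eta^{-1}(0)$,
up to homotopy, by attaching one $(n+1)$-cell for each critical vertex it contains.
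Since $T$ is contractible, $\tW_S$ is $(n-1)$-connected. In particular it is the
universal cover. Moreover,
\[
H_n(\tW_S)\cong H_{n+1}(T,\eta^{-1}(0))=
\bigcup_{t>0}H_{n+1}\big(\eta^{-1}[-t,t],\eta^{-1}(0)\big).
\]
The successive quotients of this filtration are free abelian, with bases indexed by
critical vertices.

Now let $S=\A_0$, so that each $C_i$ is isomorphic to $\C^*$. The deck
transformations are the lifts of translations of $(u_0,\dots,u_n)$ by elements of
$(2\pi\Z)^{n+1}$ with sum zero. They act on $T$ factor by factor and preserve
$\eta$, hence the filtration. Every $\Lambda_i$ is non-empty and periodic, so there
are critical vertices of arbitrarily large height. Thus the filtration does not
stabilize, even after tensoring with $\Bbbk$.
\end{proof}

\section{Projective groups with hyperbolic conjugates}\label{sec:proof}

We now combine the preceding sections to prove Theorem \ref{thm:main} and Corollary
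\ref{cor:list}.

\subsection{}\label{ss:ST}
We need the following theorem of Stover and Toledo \cite[Theorem~1.2 and \S5]{ST},
stated for our lattices. \emph{If $n\ge2$ and $D$ is a smooth, possibly
disconnected, totally geodesic divisor in $\Gamma(N)\backslash\BB$, then $\cO(D)$
acquires a square root on some finite unramified cover.} That cover, and every
further one, has a double cover branched along the preimage of $D$.

\subsection{}
Choose $\alpha\in\cO_K$ with $\alpha>n$ and with negative conjugate, and put
\[
h=|x_1|^2+\dots+|x_n|^2-\alpha|x_0|^2 .
\]
The ball $\BB=\{\sum|z_i|^2<\alpha\}$ meets every non-empty intersection of members
of the arrangement $\A_0$ of \S\ref{ss:model}. Choose normals in $L$ for $\A_0$,
taking $\alpha e_i\pm e_0$ for $H_i^\pm$. Choose $R$ large enough for Theorem
\ref{thm:sparse} to apply to both $\cC$ and $\cC'$. Then choose $N$ as in Corollary
\ref{cor:sparse}.

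The hyperplanes of types $H_1^+$ and $H_1^-$ are pairwise disjoint. By
\S\ref{ss:ST}, there is $\Gamma\subset\Gamma(N)$ of finite index such that
$X=\Gamma\backslash\BB$ has a double cover $Y_1$ branched along their image. We may
take $\Gamma$ normal in $U(L,h)$. The transposition $s_i$ of $z_i$ and $z_{i+1}$ then
acts on $X$, and exchanges the types $H_i^\pm$ and $H_{i+1}^\pm$. Put
\[
Y_{i+1}=s_i^*Y_i,\qquad Y=Y_1\times_X\dots\times_X Y_n .
\]
For $0<i<n$, the image of $J_i$ in $X$ is fixed pointwise by $s_i$. Over it, $Y_i$
and $Y_{i+1}$ are therefore canonically identified. Let $Z_i\subset Y$ be the locus
over this image where the $i$-th and $(i+1)$-st coordinates agree. Let $Z_0$ and
$Z_n$ be the full preimages of the images of $J_0$ and $J_n$. Let $\Y$ be $Y$ with
order $2$ along $Z_0,\dots,Z_n$.

Let $\A$ consist of all hyperplanes of types $H_i^\pm$, together with the
$\Gamma$-translates of $J_0,\dots,J_n$. It is a subarrangement of the one in Section
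\ref{sec:galois}, so Corollary \ref{cor:sparse} applies to it and to its conjugates.
For $V\subset\BB$, we write $\Y_V$ for the pull-back of $\Y$ to $V$.

\begin{lemma}\label{lem:local}
Let $V$ be a piece contained in a ball of radius $R$. Let $g$ be a type-preserving
congruence from $S(V)$ to $S\subset\A_0$. Then $S$ is admissible, and $g$ lifts to an
isomorphism $\Y_V\cong(\W_S)_{gV}$.
\end{lemma}

\begin{proof}
Suppose that $S(V)$ contains $\gamma J_i$, with $\gamma\in\Gamma$ and $0<i<n$, and a
hyperplane of type $H_i^\pm$. They meet at a point of $V$. The reflection
$\gamma s_i\gamma^{-1}$ fixes that point, and produces a hyperplane of type
$H_{i+1}^\pm$ through it. The converse is symmetric, so $S$ is admissible.

Since $V$ is contractible, a double cover of $V$ is determined by its branch
divisor. So $Y_i$ becomes $y_i^2=f_i(z_i)$ over $gV$. If $J_i\in S$ with $0<i<n$, the
identification of $Y_i$ with $Y_{i+1}$ over the connected set $J_i\cap gV$ reads
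$y_{i+1}=\pm y_i$, with a constant sign. Changing the signs of $y_2,\dots,y_n$ in
turn makes all these signs positive.
\end{proof}

Small balls are pieces, so $Y$ is smooth and $\sum Z_i$ has simple normal crossings.
The set $\A_0$ is a cluster, and $\Y$ is connected over its core. Hence $Y$ is
connected.

\subsection{}
It remains to replace $\Y$ by a manifold. Recall that a map is \emph{$n$-connected}
if it is bijective on $\pi_q$ for $q<n$ and surjective on $\pi_n$. The next lemma
combines a covering trick in the spirit of Kresch and Vistoli \cite{KV} with the
Lefschetz theorem for cyclic covers; compare Cornalba \cite{Cor}.

\begin{lemma}\label{lem:manifold}
There is a smooth connected projective variety $M$ with a morphism $M\to\Y$, finite
and surjective over $Y$, such that $M^\sigma\to\Y^\sigma$ is $n$-connected for every
$\sigma\in\Aut(\C)$.
\end{lemma}

\begin{proof}
On $\Y$, the bundle $\cO_Y(Z_i)$ has a tautological square root $\mathcal L_i$.
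Choose a divisor $\Theta$ on $Y$ such that each $Z_i+2\Theta$ is very ample. Choose
general members $\Delta_{i1},\dots,\Delta_{in}$ of $|Z_i+2\Theta|$, so that
$\sum Z_i+\sum\Delta_{ij}$ has simple normal crossings. Form successively the double
covers branched along the $\Delta_{ij}$, using the square roots
$\mathcal L_i(\Theta)$. Each stage is a smooth orbifold. Let $M$ be the last one.

An isotropy element involving the generator along $Z_i$ changes the signs of the
square roots of the equations of $\Delta_{i1},\dots,\Delta_{in}$. Since
$Z_i\cap\Delta_{i1}\cap\dots\cap\Delta_{in}=\emptyset$, it fixes no point upstairs. So
$M$ is a manifold. It is finite over $Y$, hence projective.

The construction commutes with $\sigma$. It thus suffices to show that a double
cover $\Y''\to\Y'$ branched along a smooth ample divisor $\Delta=\{s=0\}$ is
$n$-connected. Let $C\subset\Y'$ be the complement of an open tubular neighborhood of
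$\Delta$. For a suitable metric, $-\log\|s\|$ is strictly plurisubharmonic in the
orbifold charts. So a Morse function close to $\log\|s\|$ has all its indices at
least $n$, and $(C,\partial C)$ is $(n-1)$-connected. Up to homotopy, the classifying
space of $C$ is then obtained from that of $\partial C$ by attaching cells of
dimension at least $n$. The cover is unramified over $C$, so each cell has two
lifts. The tubular neighborhoods in $\Y'$ and $\Y''$ both retract onto $\Delta$. Thus
both spaces are built from $\Delta$ with cells of dimension at least $n$, and each
$n$-cell of $\Y'$ occurs twice in $\Y''$, with the same attaching map. The claim
follows.
\end{proof}

\subsection{}
We prove Theorem \ref{thm:main} for the variety $M$ of Lemma \ref{lem:manifold}. Since
$n\ge2$, we have $\pi_1(M^\sigma)=\pi_1(\Y^\sigma)$ for all $\sigma$.

Part \eqref{a2}. By Lemmas \ref{lem:local} and \ref{lem:convex}(1), the orbifold over
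each core is an open part of some $\W_S$ into which $\W_S$ flows. By Proposition
\ref{prop:model}, its components are developable, with $(n-1)$-connected universal
covers. Theorem \ref{thm:sparse}(1) shows that $\tY$ is $(n-1)$-connected. Hence so
is $\tM$, and $G$ is of type $\F_n$.

The group $G$ permutes the summands in Theorem \ref{thm:sparse}(1). Let $C$ be a
component over the core of $\A_0$. The stabilizer of this core in $\Gamma$ is finite,
hence trivial. So the stabilizer of $C$ in $G$ is $P=\pi_1(\W)$, and $H_n(\tY)$ has
the direct summand
\begin{equation}\label{eq:ind}
\Z G\otimes_{\Z P}H_n(\tW).
\end{equation}
The module $H_n(\tM)$ maps onto $H_n(\tY)$. By Proposition \ref{prop:model},
$H_n(\tM,\Bbbk)$ is therefore not finitely generated over $\Bbbk G$. On the other
hand, the cellular chains of $\tM$ through degree $n$ form a partial resolution of
$\Bbbk$ by finitely generated free modules. If $G$ were of type $FP_{n+1}(\Bbbk)$,
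Schanuel's lemma would make the module of $n$-cycles finitely generated, a
contradiction.

Part \eqref{a3}. Type $FP_{n+1}$ is invariant under commensurability up to finite
kernels \cite[Proposition~2.7]{DPS}.

Part \eqref{a1}. The manifold $M\times_X\BB$ is finite over $\BB$, hence Stein.
Unramified covers of Stein manifolds are Stein \cite{St}, so $\tM$ is Stein. By
\cite{AF} it has the homotopy type of an $n$-dimensional complex. Being
$(n-1)$-connected, it is a wedge of $n$-spheres up to homotopy. The wedge is
infinite, by the proof of Part \eqref{a2}.

Part \eqref{a4}. Pull $\Y^\sigma$ back to the ball that covers $X^\sigma$. By Corollary
\ref{cor:sparse}(2), Theorem \ref{thm:sparse}(2) applies to each component. So the
universal cover of $\Y^\sigma$ is a contractible manifold with a Gromov hyperbolic
length metric. The group $\pi_1(M^\sigma)$ acts on it properly and cocompactly by
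isometries, and is therefore word-hyperbolic. The universal cover of $M^\sigma$ is
$(n-1)$-connected by Lemma \ref{lem:manifold}, and is Stein as in Part \eqref{a1}.
\hfill\qed

\subsection{}
To prove Corollary \ref{cor:list}, take distinct primes $p_1,\dots,p_s$ and put
$K_j=\Q(\sqrt{p_j})$. Choose $\sigma_j\in\Aut(\C)$ non-trivial on $K_j$ and trivial on
the other $K_i$. Let $X_j$ be the variety of Theorem \ref{thm:main} for $(n_j,K_j)$,
or a point if $n_j=\infty$. The varieties
\[
M_i=\prod\nolimits_j X_j^{\sigma_i\sigma_j^{-1}}
\]
are mutually conjugate, and have Stein universal covers. For $j\ne i$, the
automorphism $\sigma_i\sigma_j^{-1}$ is non-trivial on $K_j$. So $\pi_1(M_i)$ is the
product of $\pi_1(X_i)$ with groups of type $\F_\infty$, and has finiteness length
$n_i$. \hfill\qed

\section{A surface with an aspherical conjugate}\label{sec:surface}

For Theorem \ref{thm:asph} we use a different local model, which needs no orbifold
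structure on the final surface.

\subsection{}
Let $K=\Q(\sqrt3)$, so that $E$ contains $\omega=e^{2\pi\sqrt{-1}/3}$. The convex
domain $\Omega=\{(z,w)\mid\re w>|z|^2\}$ is projectively equivalent to a ball.
Consider seven lines, where $k\in\Z/3$:
\begin{gather*}
H_k=\{w=2+2\omega^{-k}z+\epsilon_k\},\qquad A_k=\{\ell_k=0\},\qquad
A_\infty=\{\ell_\infty=0\},\\
\ell_k=bz+\omega^k(b-w),\qquad \ell_\infty=(1-\omega)(b-w).
\end{gather*}
Here $b$ is a large integer, $\epsilon_0>0$ is a small rational number, and
$\epsilon_1=\epsilon_2=0$. The four lines $A_k,A_\infty$ pass through $p=(0,b)$. Let
$\W$ now be the blow-up of $\Omega$ at $p$, with order $2$ along the strict transforms
of the seven lines.

\begin{lemma}\label{lem:seven}
The group $\pi_1(\W)$ is not of type $FP_3$.
\end{lemma}

\begin{proof}
The set $H_k\cap\Omega$ lies in $\{\re w<8,\ |\im w|<4\}$, and projects onto a disc
close to $\{|z-\omega^k|<\sqrt3\}$. The three $H_k$ cross pairwise near $(0,2)$. In
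\[
\Omega'=\Omega\cap\{\re w<11,\ |\im w|<20\},
\]
the line $A_k$ is close to $\{z=-\omega^k\}$, and meets exactly those $H_j$ with
$j\ne k$. Put $\varphi_k=\re(\omega^{-k}z)$. We cut $\Omega$ into convex sets and apply
van Kampen's theorem, using Lemma \ref{lem:convex}(1) to identify the groups.

The part of $\Omega'$ where all $\varphi_k>-0.9$ meets only the $H_k$, and contains
their crossings. Its group is that of three generic lines, namely $(\Z/2)^3$,
generated by meridians $h_0,h_1,h_2$. Drop the three inequalities one at a time. At
step $k$ we attach a convex set in $\{\varphi_k<-0.8\}$ along its intersection with
the strip $\{-0.9<\varphi_k<-0.8\}$. The intersection meets only the two lines $H_j$
with $j\ne k$, and they are disjoint in the attached set. That set also meets $A_k$,
and flows into a thin neighborhood of $A_k$. So the meridian $a_k$ is central in its
group, which is the product of $\langle a_k\rangle=\Z/2$ and the group of the
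intersection. Step $k$ therefore adds an involution $a_k$ commuting with $h_j$ for
$j\ne k$. We base $a_k$ at $(0,10.5)$ by a straight segment in the line $w=10.5$.

The set $\Omega\cap\{\re w<11\}$ flows into $\Omega'$. The set $\Omega\cap\{\re w>10\}$
meets only the four lines through $p$. Over it, $\W$ retracts onto the exceptional
curve, a sphere with four points of order $2$. The overlap meets only
$A_0,A_1,A_2$, and its group is the free product of the $\langle a_k\rangle$. So the
last gluing adds the single relation $(a_0a_1a_2)^2=1$, and
\[
\pi_1(\W)=\big\langle a_k,h_k\ \big|\ a_k^2,\ h_k^2,\ (a_0a_1a_2)^2,\
[h_j,h_k],\ [h_j,a_k]\ (j\ne k)\big\rangle .
\]

The retract $T=\langle a_0,a_1,a_2\rangle$ is $\Z^2\rtimes\{\pm1\}$. Put
$T_j=\langle a_k\mid k\ne j\rangle$, so that $T/T_j\cong\Z$. The kernel of the
retraction is generated by the involutions $th_jt^{-1}$, with $t\in T/T_j$. Its only
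further relations say that $th_jt^{-1}$ and $th_kt^{-1}$ commute, for $t\in T$. Since
$T=T_jT_k$ for $j\ne k$, the kernel is the direct product of three copies of
$\ast_{\Z}\,\Z/2$. The subgroup $\Z^2$ acts on these by all triples of shifts with sum
zero. Hence $\pi_1(\W)$ has a subgroup of index $2$ isomorphic to the kernel of the sum
map $(\Z*\Z/2)^3\to\Z$. That kernel is commensurable to the kernel of a surjection
from a product of three non-abelian free groups to $\Z$. By
\cite[Corollary~2.14]{DPS}, it is not of type $FP_3$.
\end{proof}

\subsection{}
We finish the proof of Theorem \ref{thm:asph}. Since $E$ is dense in $\C\times\C$ under
$(\iota,\iota')$, there is a form $h$ as in \S\ref{ss:arith} whose ball $\BB$ is
arbitrarily close to $\Omega$ in the projective plane. The seven lines are transverse
to $\partial\Omega$, and no two meet there. So replacing $\Omega$ by $\BB$ does not
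change the topology of $\W$.

Let $\A_0$ be this arrangement. We have $\ell_k-\ell_{k+1}=\omega^k\ell_\infty$. We can
therefore choose the normals of $A_0,A_1,A_2,A_\infty$ so that any two of them
generate the same $\cO_E$-module. Choose $R$ and $N$ as before. Suppose that
hyperplanes $v^\perp$ and $v'^\perp$ of two of these four types meet. By
\eqref{eq:inner}, suitable $\cO_E$-combinations of $v$ and $v'$ define hyperplanes of
the other two types through the same point. So the union $D$ of these four divisors
has only ordinary quadruple points as singularities.

By \S\ref{ss:ST}, all seven divisors have square roots on some
$X=\Gamma\backslash\BB$. Form the fiber product of the double covers branched along
$D$ and along the three divisors of types $H_k$. It is connected, and is smooth
except over the quadruple points. There it has an equation $s^2=f(x,y)$, with $f$ a
quartic form with distinct roots. Blowing up these points of $X$ and normalizing
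gives a smooth projective surface $M$, in which each singular point is replaced by an
elliptic curve.

The proof in \S\ref{ss:part1} applies to the pull-backs of $M$ and $M^\sigma$ to their
balls, for three reasons. First, the vector fields of Lemma \ref{lem:convex} and Step
3 are radial or zero near each zero-dimensional flat, so their flows lift to the
blow-up. Second, zero-dimensional flats are always new, so the components over the
sets $V_i^-$ are contractible. Third, a component over a central piece is contractible
or homotopy equivalent to an elliptic curve, so its universal cover is contractible.

If $\sigma$ is non-trivial on $K$, there are no clusters. The universal cover of
$M^\sigma$ is then acyclic, and $M^\sigma$ is aspherical.

For $M$ itself, let $W$ be the part over the core of $\A_0$. It is homotopy equivalent
to a finite cover of $\W$, and to a finite complex, being semialgebraic. By Lemma
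\ref{lem:seven}, $\pi_2(W)$ is not finitely generated over $\Z\pi_1(W)$. As in
\eqref{eq:ind}, the module induced from $\pi_2(W)$ is a direct summand of $\pi_2(M)$.
Hence $\pi_1(M)$ is not of type $FP_3$, and \cite[Proposition~2.7]{DPS} completes the
proof. \hfill\qed

\end{document}
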